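\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{On Bulk Universality for Multiplicative Deformations of Arbitrary Invariant Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\centerline{{\it 2020 Mathematics Subject Classification.} Primary 60B20; Secondary 15B52, 46L54}

\begin{abstract}
We study the matrices $H_n=\Sigma_n^{1/2}W_n\Sigma_n^{1/2}$, where $\Sigma_n\ge0$ and $W_n$ is an arbitrary orthogonally or unitarily invariant random matrix independent of $\Sigma_n$. The counting measures of $\Sigma_n$ and $W_n$ are assumed to converge weakly in probability, with no bounds on norms or supports. We prove that the local statistics at every fixed bulk point are those of the GOE or GUE, except in three explicit degenerate cases, in each of which this can fail. For non-random spectra, and under a non-concentration condition for random ones, the correlation functions converge locally uniformly. They do so even after division by the Vandermonde factor, so the level repulsion is asymptotically exact at arbitrarily small distances.
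\end{abstract}

\section{Introduction.}

The universality conjecture predicts that, on the scale of the mean spacing, the bulk eigenvalues of a large random matrix remember only its symmetry class. We begin with its precise form. Put $\beta=1$ for real and $\beta=2$ for complex matrices, and let $\mathbb G_n$ be $O(n)$ or $U(n)$ respectively. For $\beta=1$ the word ``Hermitian'' means ``real symmetric''.

The Normalized Counting Measure (NCM) of a Hermitian matrix with eigenvalues $\lambda_1,\dots,\lambda_n$ is $N_n=n^{-1}\sum_j\delta_{\lambda_j}$. The correlation function $R_k^{(n)}$ is the density of $\E\sum\delta_{(\lambda_{j_1},\dots,\lambda_{j_k})}$, where the indices are distinct. Suppose that $N_n$ tends to a measure $N$, and put $f(z)=\int(\lambda-z)^{-1}N(d\lambda)$ and
\[
\mathrm{bulk}\,N=\{\lambda_0:\ f(\lambda_0+i0)\text{ exists and is finite},\quad \rho(\lambda_0):=\pi^{-1}\Im f(\lambda_0+i0)>0\}.
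\]
This set contains every open interval on which $N$ has a positive H\"older continuous density. By the sine process we mean the bulk limit of the GOE or GUE, scaled to unit density. Its correlation functions $R_k^\beta$ are Pfaffians or determinants with bounded entries \cite{Me}; for example, $R_k^2(x)=\det\{\sin\pi(x_i-x_j)/\pi(x_i-x_j)\}$. Universality at $\lambda_0\in\mathrm{bulk}\,N$ consists of two assertions:

(i) for every $k$, locally uniformly in $x\in\mathbb R^k$,
\[
\widehat R_k^{(n)}(x):=\frac1{(n\rho(\lambda_0))^k}R_k^{(n)}\Big(\lambda_0+\frac{x_1}{n\rho(\lambda_0)},\dots,\lambda_0+\frac{x_k}{n\rho(\lambda_0)}\Big)\longrightarrow R_k^\beta(x);
\]

(ii) the probability that $[a,b]$ contains none of the points $n\rho(\lambda_0)(\lambda_j-\lambda_0)$ tends to the gap probability of the sine process.

Results of this kind are known for matrix models \cite{PS,DKMVZ}, for Wigner matrices \cite{Jo,EPRSY,TV,LSY} and for sample covariance matrices with identity population \cite{PY}. In the absence of exact formulas, (i) is usually obtained only after integration against a test function, and sometimes after averaging over $\lambda_0$. A recent approach through loop equations is developed in \cite{BH} and applied to polynomials of Wigner matrices in \cite{Poly}.

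The ensemble of the present paper is
\begin{equation}\label{H}
H_n=\Sigma_n^{1/2}W_n\Sigma_n^{1/2},
\end{equation}
where $\Sigma_n\ge0$, and $W_n$ is a Hermitian matrix, independent of $\Sigma_n$, whose law is invariant under conjugation by $\mathbb G_n$. The matrix $W_n$ need not be positive, and its spectrum may be non-random. Let $\mu_n,\nu_n$ be the NCMs of $\Sigma_n,W_n$. If they converge to $\mu,\nu$, then $N$ is the free multiplicative convolution $\mu\boxtimes\nu$ \cite{Vo,CS,BV}.

The case $W_n=m^{-1}A_{m,n}A_{m,n}^*$, with an $n\times m$ Gaussian matrix $A_{m,n}$, is the deformed Laguerre ensemble. T.~Shcherbyna \cite{Sh} proved (i) and (ii) for it when $\beta=2$, $m/n\to c>1$ and $\mu$ has bounded support. Her proof rests on a determinant formula, as does the treatment of products of complex Ginibre matrices in \cite{LWZ}. For general $W_n$, local laws near the upper edge were obtained in \cite{DJ}. More is known about the additive analog $UXU^*+Y$. Its bulk local law is due to Bao, Erd\H os and Schnelli \cite{BES}, and Che and Landon \cite{CL} proved its universality for smooth test functions. They require bounded norms, one spectrum lying within $n^{-1+\varepsilon}$ of the quantiles of a continuous density, and a polynomial rate of convergence for the other spectrum.

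We determine exactly when weak convergence of $\mu_n,\nu_n$ implies universality for (\ref{H}). Call the triple $(\mu,\nu,\lambda_0)$ \emph{degenerate} if one of $\mu,\nu$ is a point mass, or $\lambda_0=0$, or
\begin{equation}\label{exc}
\mu=p\,\delta_{s_1}+(1-p)\delta_{s_2},\qquad \nu=(1-p)\delta_{\lambda_0/s_1}+p\,\delta_{\lambda_0/s_2}
\end{equation}
for some $0<p<1$ and $0<s_1<s_2$. Write $\triangle(x)=\prod_{i<j}(x_i-x_j)$.

\begin{theorem}\label{thm}
Let $\beta\in\{1,2\}$, let $\mu$ and $\nu$ be probability measures on $[0,\infty)$ and $\mathbb R$, and let $\lambda_0\in\mathrm{bulk}\,(\mu\boxtimes\nu)$. In (a) and (b) assume that $(\mu,\nu,\lambda_0)$ is not degenerate and that $\mu_n\to\mu$, $\nu_n\to\nu$ weakly in probability.

(a) On every bounded interval the process $\{n\rho(\lambda_0)(\lambda_j-\lambda_0)\}$ converges to the sine process in total variation. In particular, (ii) holds.

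(b) Let $\mu_n,\nu_n$ be non-random or, more generally, suppose that for some $\delta>0$ and all large $n$, almost surely,
\begin{equation}\label{NC}
\mu_n\big(s\,[e^{-\delta},e^{\delta}]\big)+\nu_n\big(\lambda_0s^{-1}[e^{-\delta},e^{\delta}]\big)\le1-\delta\qquad\text{for all }s>0.
\end{equation}
Then for every $k$ the function $R_k^{(n)}$ exists near $\lambda_0$ for large $n$, and for every $L$
\begin{equation}\label{main}
\lim_{n\to\infty}\ \operatorname*{ess\,sup}_{x\in[-L,L]^k}\frac{|\widehat R_k^{(n)}(x)-R_k^\beta(x)|}{|\triangle(x)|^\beta}=0 .
\end{equation}
In particular, (i) holds.

(c) If the triple is degenerate, then (ii) fails for some non-random $\mu_n\to\mu$, $\nu_n\to\nu$.
\end{theorem}

The exception (\ref{exc}) does occur in the bulk. For $p=1/2$, $\mu_n=\mu$, $\nu_n=\nu$, the matrix $H_n$ splits into $2\times2$ blocks with eigenvalues $\lambda_0e^{\pm2u}$. Here $2\sinh u=(s_2-s_1)(s_1s_2)^{-1/2}\sin\phi$, and $\phi$ runs over the principal angles between two eigenspaces. These angles are asymptotically uniform, so the limiting density is analytic and positive at $\lambda_0$, while the spectrum has a mirror symmetry there. The special role of two-point measures in the additive problem was observed in \cite{BES2}.

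Theorem \ref{thm} contains the theorem of \cite{Sh}, also when $\mu$ is a point mass. Indeed, the non-zero eigenvalues of the deformed Laguerre ensemble are distributed as those of $\Sigma'^{1/2}\Pi\Sigma'^{1/2}$, where $\Sigma'=m^{-1}A_{2m,n}^*\Sigma_nA_{2m,n}$ and $\Pi$ is a uniform projection of rank $m$ in dimension $2m$. The NCM of $\Sigma'$ converges \cite{MP}, and $f$ has finite boundary values away from zero \cite{SC}. The new triple is not degenerate, and the left side of (\ref{NC}) is at most $n/2m+1/2$. Thus (\ref{main}) holds for $c>1$, for both $\beta$, and without any condition on the support. By the case $k=1$, one may also rescale by $n^{-1}R_1^{(n)}(\lambda_0)$, as in \cite{Sh}. Other possible choices of $W_n$ are matrix models, Jacobi and inverse Wishart matrices, and the Gram matrices of products of real or complex Ginibre matrices. We obtain no rate of convergence.

In Section 2 we express $R_k^{(n)}$ through the number of solutions of a random algebraic system whose degree does not depend on $n$. This formula takes the place of the determinant formulas. It combines integral geometry with a degree bound, a combination familiar from the study of condition numbers \cite{De}. Section 3 contains the proof of Theorem \ref{thm}, followed by the proofs of the lemmas. There we use integration by parts on the group as in \cite{PV}, moment estimates in the spirit of \cite{BES,BMP}, and the two-resolvent approach to eigenvectors of \cite{CES}. The idea of comparing a measure-preserving dynamics with Dyson Brownian motion comes from \cite{BHKY,CL}.

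The letters $c,C$ stand for positive constants independent of $n$. We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms, $\av{M}=n^{-1}\Tr M$, and $n_-(M)$ for the number of negative eigenvalues of $M$.

\section{The counting formulas.}

In this section $\Sigma\ge0$ and $B=B^*$ are non-random, and their NCMs satisfy (\ref{NC}) with $\lambda_0=1$. We consider
\[
H=H(U)=\Sigma^{1/2}U^*BU\Sigma^{1/2},\qquad r_n(x)=n^{-k}R_k^{(n)}(1+x_1/n,\dots,1+x_k/n),
\]
where $U$ is Haar distributed on $\mathbb G_n$. Put $I=(e^{-\delta/2},e^{\delta/2})$. Constants depend only on $k,\delta$, and $n\ge n_0(k,\delta)$.

For a skew-Hermitian $\xi$ let $\partial_\xi$ be the derivative along $e^{t\xi}U$. If $u$ is an $n\times k$ matrix and $D$ is a Hermitian $k\times k$ matrix, then
\begin{equation}\label{grad}
\Tr Du^*(\partial_\xi H)u=\Tr\xi\,[wDw^*,B],\qquad w=U\Sigma^{1/2}u.
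\end{equation}
Let $\gamma(U)$ be the minimum of $1$ and
\[
\inf\big(\|[wDw^*,B]\|+\|[D,\Lambda]\|\big),
\]
where the infimum is over $\|D\|=1$ and over all $u,\Lambda$ with $u^*u=1$, $Hu=u\Lambda$, $\operatorname{spec}\Lambda\subset I$. It measures how easily rotations move $k$ eigenvalues.

\begin{proposition}\label{p:small}
For $t>0$ the $t$-neighborhood of $\{\gamma<t\}$ in the operator norm has Haar measure at most $(Ct)^{cn}$. Almost surely the eigenvalues of $H$ in $I$ are simple.
\end{proposition}

\begin{proof}
We may assume that $t$ is small. Let $u,\Lambda,D$ witness $\gamma(U)<t$. Put
\[
A=U\Sigma U^*,\qquad w_0=w\Lambda^{-1/2},\qquad D_0=\Lambda^{1/2}D\Lambda^{1/2},\qquad Z=Bw_0D_0w_0^*.
\]
Then $w_0^*Bw_0=1$, $ABw_0=w_0\Lambda$, $Z^j=Bw_0D_0^jw_0^*$ and $\|Z-Z^*\|<t$. Hence $\|Z\|_2^2=\Tr D_0^2+\|Z-Z^*\|_2^2/2\le C$.

The set $\{0\}\cup\operatorname{spec}D_0$ has a gap of length at least $c$. Interpolate on this set a smooth function which equals $0$ on the side of the gap containing zero and $1$ on the other side. We get a polynomial $\varphi$ of degree at most $k$ with bounded coefficients, such that $\varphi(0)=0$ and $\varphi(D_0)=vv^*$ for a $k\times l$ isometry $v$, $l\ge1$. With $w_1=w_0v$ we have
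\[
\varphi(Z)=Bw_1w_1^*,\qquad \|\varphi(Z)-\varphi(Z)^*\|+\|[vv^*,\Lambda]\|\le Ct.
\]
Put $a=w_1^*w_1>0$, $o=w_1a^{-1/2}$ and $a'=a^{1/2}v^*\Lambda v\,a^{1/2}$. Then $o^*o=1$, $\varphi(Z)^*o=o$ and $\varphi(Z)o=Boa$. Also $ABw_1=w_1v^*\Lambda v+A^{1/2}O(t)$. Therefore
\begin{equation}\label{inv}
Boa=o+O(t),\qquad Ao-oa'=A\,O(t)+A^{1/2}O(t)\,a^{1/2}.
\end{equation}
Let $a_i,a_i'$ be the ordered eigenvalues of $a,a'$, with orthonormal eigenvectors $e_i,e_i'$. We have $|\ln(a_i'/a_i)|\le\delta/2$ and $|a^{1/2}e_i'|^2\le Ca_i'$. The function $(s+\sqrt{sa_i'})/|s-a_i'|$ of $s\ge0$ is bounded by $C$ outside $a_i[e^{-\delta},e^\delta]$. So by (\ref{inv}) the vector $oe_i'$ is within $Ct$ of the spectral subspace of $A$ for this interval. Likewise, $oe_i$ is within $Ct$ of the spectral subspace of $B$ for $a_i^{-1}[e^{-\delta},e^\delta]$. By (\ref{NC}) the two dimensions add up to at most $(1-\delta)n$.

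Consequently every $U'$ with $\|U'-U\|\le t$ satisfies
\begin{equation}\label{frames}
\|U'o_1-o_2b\|\le Ct,\qquad \|o_1^*o_1-1\|\le Ct,
\end{equation}
where $b\in\mathbb G_l$ and the $i$th columns of $o_1,o_2$ lie in the unit balls of such a pair of subspaces for $\Sigma,B$. There are at most $n^C$ choices of the subspaces. For each choice, the triples $(o_1,o_2,b)$ have a $t$-net of size $(C/t)^{\beta l(1-\delta)n+\beta l^2}$. For a fixed triple, exposing the columns one at a time shows that (\ref{frames}) has probability at most $(Ct)^{\beta l(n-l)}$. The total is at most $C^nt^{\delta n/2}$, which is the first assertion.

By real analyticity the eigenvalue multiplicities are locally constant on an open set of full measure. On this set $u^*(\partial_\xi H)u$ is scalar for any orthonormal pair $u$ of eigenvectors with a common eigenvalue. If that eigenvalue is in $I$, then (\ref{grad}) with $k=2$ and $D=\diag(1,-1)$ gives $\gamma(U)=0$, which has probability zero.
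\end{proof}

Fix a decomposition $k=k_1+\dots+k_r$, and split $x\in\mathbb R^k$ into the corresponding blocks $x^{(i)}$. Let $\mathcal H$ be the space of block diagonal Hermitian matrices with blocks of sizes $k_i$. Its real dimension is
\[
d=\sum_i\big(k_i+\beta k_i(k_i-1)/2\big).
\]
For $a=1,\dots,d$ take uniform orthonormal pairs of vectors $p_a,p_a'$ and standard Gaussian $n\times k$ matrices $F_a,F_a'$, all independent of each other and of $U$. For $\theta$ in the torus $(\mathbb R/2\pi\mathbb Z)^d$ put
\begin{gather*}
\xi_a=p_ap_a'^*-p_a'p_a^*,\qquad V_\theta=e^{\theta_1\xi_1}\cdots e^{\theta_d\xi_d},\qquad U_\theta=V_\theta U,\\
F(\theta)=\sum_a(F_a\cos\theta_a+F_a'\sin\theta_a).
\end{gather*}
Let $F^{(i)}$ be the column blocks of $F$. Suppose that $1+x_j/n\in I$ are distinct simple eigenvalues of $H(U_\theta)$, and let $P_i$ be the spectral projection for the $i$th block of them. Call this choice \emph{admissible} if $s_i:=(F^{(i)*}P_iF^{(i)})^{1/2}>1$ for all $i$. In that case put
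\begin{equation}\label{h}
u_i=P_iF^{(i)}s_i^{-1},\qquad h(\theta)=\bigoplus_in\,u_i^*\big(H(U_\theta)-1\big)u_i\in\mathcal H .
\end{equation}
Thus $h$ is a $k\times k$ matrix whose eigenvalues are the $x_j$. Following the chosen eigenvalues continuously makes $h$ a smooth function near $\theta$. Define
\[
J(U,x)=\E_{\xi,F}\big\{\mathbf 1_{\rm admissible}\,|\det h'(0)|\big\}.
\]
Let $\mathcal Z(x)$ be the set of $\theta$ at which the numbers $1+x_j/n$ form an admissible choice with $h(\theta)=\diag x$ and $\det h'(\theta)\ne0$.

\begin{proposition}\label{p:count}
For almost every $x$ with all $1+x_j/n\in I$,
\begin{equation}\label{count}
r_n(x)=c_*\prod_i|\triangle(x^{(i)})|^\beta\,q_n(x),\qquad q_n(x)=\E\sum_{\theta\in\mathcal Z(x)}\frac1{J(U_\theta,x)},
\end{equation}
where $c_*>0$ depends only on $\beta,k_1,\dots,k_r$. Moreover,
\begin{equation}\label{bounds}
\sharp\mathcal Z(x)\le C\ \text{ a.s.},\qquad J(U,x)\ge c\gamma(U)^d,\qquad \E\sup_\theta\gamma(U_\theta)^{-2d}\le C.
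\end{equation}
In particular, taking $r=k$ and $r=1$,
\begin{equation}\label{minami}
r_n(x)\le C\min\{1,|\triangle(x)|^\beta\}.
\end{equation}
\end{proposition}

\begin{proof}
Proposition \ref{p:small} and a net in $\theta$ give $\Prob\{\inf_\theta\gamma(U_\theta)<t\}\le(C/t)^d(Ct)^{cn}$. This proves the last bound in (\ref{bounds}).

To estimate $J$, put $\mathcal A_a=\bigoplus u_i^*\partial_au_i$, where $\partial_a=\partial/\partial\theta_a$. Differentiate (\ref{h}) and the identity $P_iF^{(i)}=u_is_i$ at $\theta=0$. In each block we get
\[
\partial_ah=n\,u^*(\partial_{\xi_a}H)u+[h,\mathcal A_a],\qquad \mathcal A_as+s\mathcal A_a=\zeta_a-\zeta_a^*,
\]
where $\zeta_a=u^*F_a'+u^*(\partial_aP)(1-P)F$. Since $s>1$, this shows that $J<\infty$.

Condition on the $\xi_a$, $F_a'$ and $P_iF^{(i)}$. Then $\det h'(0)$ is a polynomial of degree at most $d$ in the second terms of the $\zeta_a$, and these form a centered Gaussian vector of bounded dimension. By the equivalence of norms on polynomials, the expected modulus is at least $c$ times the modulus at zero. Hence for a lower bound we may drop these terms. After that the vectors $\partial_ah$ are independent given the $P_iF^{(i)}$.

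Let $Z$ be skew-Hermitian of rank at most $2k$. Integrating first over $p_a'$, we find
\[
\E|n\Tr\xi_aZ|\ge c\sqrt n\,\E\big(|Zp_a|-|p_a^*Zp_a|\big)\ge c\|Z\|.
\]
The event that $1<s_i<2$ for all $i$ has probability at least $c$. On it, $\mathcal A_a$ is a centered Gaussian skew-Hermitian block matrix, independent of $\xi_a$, with covariance bounded below. So (\ref{grad}) gives $\E|\Tr D\,\partial_ah|\ge c\gamma(U)\|D\|$ for every $D\in\mathcal H$. The modulus of the determinant is the product of the distances from each $\partial_ah$ to the span of the preceding ones. Thus $J\ge c\gamma^d$.

We now bound $\sharp\mathcal Z(x)$. For almost every $x$, almost surely no $1+x_j/n$ is an eigenvalue of $H(U)$. Since $e^{t\xi_a}=1+\xi_a\sin t+\xi_a^2(1-\cos t)$, the entries of $H(U_\theta)$ are polynomials of bounded degree in $\cos\theta_a,\sin\theta_a$. The range of $H(U_\theta)-H(U)$ lies in a space $\mathcal V$ of dimension at most $4d$ which does not depend on $\theta$. An eigenvector of $H(U_\theta)$ with eigenvalue $1+x_j/n$ therefore lies in $(H(U)-1-x_j/n)^{-1}\mathcal V$. Hence the equations
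\[
\|H(U_\theta)u-u(1+\diag x/n)\|_2^2=0,\qquad u^*u=1,\qquad b_i^*\big(u_i^*F^{(i)}(\theta)-1\big)b_i=1,
\]
for $\theta$, $u=(u_1,\dots,u_r)$ and square matrices $b_i$, define a real algebraic set of bounded degree in a bounded number of variables. By Milnor's theorem \cite{Mi} the number of its connected components is bounded, whatever the coefficients are. The points of $\mathcal Z(x)$ are isolated points of its projection to the torus. This proves (\ref{bounds}).

Finally, $\partial_aU_\theta=\xi_a'U_\theta$, where $\xi_a'$ is the conjugate of $\xi_a$ by a matrix depending only on $\theta,\xi_1,\dots,\xi_{a-1}$. So the joint law of $U_\theta$, $\xi_a'$, $F(\theta)$, $\partial_aF(\theta)$ does not depend on $\theta$. Let $\varphi\ge0$ be a function on $\mathcal H$ which depends only on the spectra of the blocks. Summing over the choices of the $r$ sets of eigenvalues in $I$, we obtain
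\[
\E\sum\varphi(\diag x)=\E\int\frac{d\theta}{(2\pi)^d}\sum_{\rm admissible}\varphi(h(\theta))\,\frac{|\det h'(\theta)|}{J(U_\theta,x)} .
\]
By the area formula the right side is the integral of $\varphi$ over $\mathcal H$ against the expected sum of $(2\pi)^{-d}J^{-1}$ over regular preimages. This expected sum is invariant under block conjugations, because the law of $F$ is invariant under right multiplication by $\prod\mathbb G_{k_i}$. Weyl's integration formula in each block gives (\ref{count}).
\end{proof}

\section{Proof of Theorem \ref{thm}.}

For (c) it is enough to make $\lambda_0$ an eigenvalue almost surely. If one of the measures is a point mass, take the corresponding matrix scalar and adjust one eigenvalue of the other. If $\lambda_0=0$, let $W_n$ be singular. In the case (\ref{exc}), let the multiplicities of $s_1$ in $\Sigma_n$ and of $\lambda_0/s_1$ in $W_n$ add up to $n+1$.

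We turn to (a) and (b). Dividing $W_n$ by $\lambda_0$, we assume that $\lambda_0=1$. Until the last step the spectra are non-random, so that $H_n=H(U)$ with $\Sigma=\Sigma_n$, $B=B_n$. The substitution $(\Sigma,B)\to(s\Sigma,B/s)$ preserves $H$. By the Borel--Cantelli lemma we can choose $s\in[1,2]$ so that afterwards $\nu(\{-1\})=0$ and $\|(1+B)^{-1}\|\le n^3$ for large $n$. Put
\[
A=U\Sigma U^*,\qquad X_\lambda=\frac A{A+\lambda},\qquad Y=-\frac1{1+B},\qquad K(\lambda)=X_\lambda+Y,
\]
and write $X=X_1$, $K=K(1)$. Note that $0\le X\le1$. Direct multiplication gives
\begin{equation}\label{lin}
\begin{gathered}
K(\lambda)=(1+B)^{-1}(BA-\lambda)(A+\lambda)^{-1},\\
\frac1{H-\lambda}+\frac1{\Sigma+\lambda}=\frac{\Sigma^{1/2}}{\Sigma+\lambda}\,U^*K(\lambda)^{-1}U\,\frac{\Sigma^{1/2}}{\Sigma+\lambda}.
\end{gathered}
\end{equation}
For $\lambda>0$ the matrix $K(\lambda)$ is non-increasing, and the dimension of its kernel is the multiplicity of $\lambda$ in $H$. Hence
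\begin{equation}\label{inertia}
\sharp\{j:\lambda\le\lambda_j<\lambda'\}=n_-(K(\lambda'))-n_-(K(\lambda)),\qquad 0<\lambda<\lambda'.
\end{equation}

We first study the eigenvalues $\kappa_j$ of $K$ near zero. Let $\mu_X,\mu_Y$ be the limiting NCMs of $X,Y$, and consider the system
\begin{equation}\label{sub}
\int\frac{\mu_X(dx)}{x-\omega_1}=\int\frac{\mu_Y(dy)}{y-\omega_2}=\frac1{z-\omega_1-\omega_2}.
\end{equation}

\begin{lemma}\label{l:det}
Condition (\ref{NC}) holds for some $\delta>0$ and all large $n$. At $z=0$ the system (\ref{sub}) has a solution with $\Im\omega_1,\Im\omega_2>0$ at which its Jacobian is invertible and
\begin{equation}\label{dens}
\Im\int\frac{x(1-x)}{x-\omega_1}\,\mu_X(dx)=\pi\rho(1).
\end{equation}
\end{lemma}

By the implicit function theorem, the same system at $z=0$ with the NCMs of $X,Y$ has a solution which converges to that of Lemma \ref{l:det}. From now on $\omega_1,\omega_2$ denote this $n$-dependent solution. Put
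\[
M_1=(X-\omega_1)^{-1},\qquad M_2=(Y-\omega_2)^{-1},\qquad g_0=\av{M_j}=-(\omega_1+\omega_2)^{-1}.
\]
The invertibility of the Jacobian means that
\begin{equation}\label{stab}
|\alpha_1|+|\alpha_2|\le C\sum_{j=1,2}\big|\av{M_j^2}\alpha_j-g_0^2(\alpha_1+\alpha_2)\big|,\qquad\alpha_1,\alpha_2\in\mathbb C.
\end{equation}

Let $G=G(z)=(K-z)^{-1}$ and $g=\av G$. A \emph{test matrix} of type 1 or 2 is $\varphi(X)$ or $\varphi(Y)$ respectively, where $\varphi$ may depend on $n$ but stays in a compact subset of $C[0,1]$ or $C(\mathbb R\cup\{\infty\})$. We write $a\prec b$ or $a=O_\prec(b)$ if $\Prob\{|a|>n^\varepsilon b\}\le n^{-p}$ for all $\varepsilon,p>0$ and large $n$. The symbols $O_P,o_P$ refer to bounds in probability.

\begin{lemma}\label{l:local}
There is $c>0$ such that for a test matrix $T$ of type $j$, for $z=E+i\eta$ with $|z|\le c$, for $1\le s\le n\eta$ and for any $p$,
\[
\Prob\big\{|\av{(G-M_j)T}|>C\big(|z|+s/(n\eta)\big)\big\}\le C_ps^{-p}.
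\]
\end{lemma}

In particular, the functions $\zeta\mapsto g(\zeta/n)$ on the upper half-plane form a tight family. Also, for $|E|\le c/2$ and $\eta\ge c/n$,
\begin{equation}\label{number}
\sharp\{j:|\kappa_j-E|\le\eta\}\prec n\eta,\qquad \|G\|_1\prec n,\qquad\|G\|_2^2\prec n/\eta.
\end{equation}
The next lemma says that a polynomial in $X$, compressed to the eigenvectors with small $\kappa_j$, is nearly scalar.

\begin{lemma}\label{l:eth}
Let $\varphi$ be a real polynomial, $\overline{\varphi(X)}=\av{\varphi(X)M_1M_1^*}/\av{M_1M_1^*}$ and $Q=\varphi(X)-\overline{\varphi(X)}$. For $\eta_*=n^{-4/7}$,
\[
\|\eta_*^2\,G(i\eta_*)QG(i\eta_*)^*\|\prec n^{-1/14}.
\]
In particular, $\|P_*QP_*\|\prec n^{-1/14}$ for the spectral projection $P_*$ of $K$ on $[-\eta_*,\eta_*]$.
\end{lemma}

These two lemmas allow us to compare the Laplacian of $\mathbb G_n$ with the generator of Dyson Brownian motion.

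\begin{lemma}\label{l:sine}
The process $\{n\kappa_j\Im g_0/\pi\}$ converges in law to the sine process.
\end{lemma}

To return to $H$, put $a_0=\overline{X(1-X)}$ and $G_x=G(a_0x/n)$. By (\ref{dens}), $a_0\Im g_0\to\pi\rho(1)$.

\begin{lemma}\label{l:transfer}
For $y\in\mathbb R$ there are $\varepsilon_n=\varepsilon_n(U)$ with $1/\varepsilon_n=O_P(1)$ such that, uniformly in the complex disk $|x-y|\le\varepsilon_n$,
\[
\|G_x\|_2=O_P(n),\qquad\|K(1+x/n)^{-1}-G_x\|_1=o_P(n).
\]
With probability tending to one, $n_-(K(1+y/n))=n_-(K-a_0y/n)$.
\end{lemma}

By (\ref{inertia}) and Lemmas \ref{l:sine}, \ref{l:transfer}, the process $\{n\rho(1)(\lambda_j-1)\}$ converges in law to the sine process. The bound (\ref{minami}) controls all moments of the number of its points in a bounded interval. Therefore
\begin{equation}\label{weak}
\widehat R_k^{(n)}(x)\,dx\to R_k^\beta(x)\,dx\quad\text{vaguely}.
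\end{equation}

It remains to exclude oscillations of the densities. Fix $y\in\mathbb R^k$. After a permutation, its coordinates form blocks of sizes $k_1,\dots,k_r$ with distinct values $y_1,\dots,y_r$. We use Section 2 with this decomposition.

Let $\mathbf p$ be the $n\times2d$ matrix with columns $p_a,p_a'$. Then $V_\theta=1+\mathbf p\,v(\theta)\mathbf p^*$, where $v$ is a trigonometric polynomial whose coefficients are polynomials in the entries of $\mathbf p^*\mathbf p$. Let $K_\theta(\lambda)$ be the matrix $K(\lambda)$ at $U_\theta$. For $\lambda=1+x/n$, $x\in\mathbb C$, we have
\begin{equation}\label{pert}
K_\theta(\lambda)=K(\lambda)+S_x\mathcal T_nS_{\bar x}^*,\qquad S_x=(\mathbf p,\,X_\lambda\mathbf p),\qquad
\mathcal T_n=\begin{pmatrix}v\,\mathbf p^*X_\lambda\mathbf p\,v^*&v\\ v^*&0\end{pmatrix}.
\end{equation}
Thus the effect of the rotation is governed by the $4d\times4d$ matrix $\Gamma_n(x)=S_{\bar x}^*K(\lambda)^{-1}S_x$.

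\begin{lemma}\label{l:gamma}
Every subsequence has a further subsequence along which the pairs $(U,\mathbf p)$ can be realized on one probability space with the following properties. Almost surely there are $\varepsilon,C$, independent of $n$, such that for large $n$ and on the disks $|x-y_i|\le\varepsilon$
\begin{equation}\label{asb}
\|K(\lambda)^{-1}\|_2\le Cn,\qquad\|K(\lambda)^{-1}S_x\|\le C\sqrt n,\qquad\sup_\theta\gamma(U_\theta)^{-1}\le C.
\end{equation}
On these disks $\Gamma_n$ converges uniformly to a function $\Gamma$, and $\mathcal T_n$ converges with all $\theta$-derivatives to a non-random $\mathcal T(\theta)$. Moreover, $\Gamma'(y_i)>0$, and the joint law of the Hermitian matrices $\Gamma(y_1),\dots,\Gamma(y_r)$ is absolutely continuous.
\end{lemma}

Absolute continuity makes the solutions counted in (\ref{count}) stable under small changes of $x$. This leads to the last lemma.

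\begin{lemma}\label{l:osc}
The essential oscillation of $q_n$ on the ball $|x-y|\le\varepsilon$ tends to zero as $n\to\infty$ and then $\varepsilon\to0$.
\end{lemma}

The functions $q_n$ are bounded, and the factors of $\triangle(x)$ which join different blocks do not vanish at $y$. So (\ref{count}) and Lemma \ref{l:osc} have the following consequence. Given $\varepsilon'>0$, each point of $\mathbb R^k$ has a neighborhood on which, for large $n$, the function $\widehat R_k^{(n)}/|\triangle|^\beta$ is within $\varepsilon'$ of a constant $c_n=O(1)$. By (\ref{weak}), $R_k^\beta/|\triangle|^\beta$ is there within $\varepsilon'$ of every limit point of $c_n$. Covering $[-L,L]^k$ by finitely many such neighborhoods, we obtain (\ref{main}).

On a bounded interval, the density of the configurations with exactly $k$ points is given by the inclusion--exclusion series in the integrals of $\widehat R^{(n)}_{k+l}$, and it lies between consecutive partial sums. The limiting series converges absolutely, since $R_k^\beta\le C^kk^{k/2}$ by Hadamard's inequality. Hence these densities converge, and Scheff\'e's lemma gives convergence in total variation.

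Finally, let the spectra be random, and condition on them. Every subsequence has a further one along which $\mu_n,\nu_n$ converge almost surely. So the conditional total variation distance tends to zero in probability, and (a) follows by averaging. Under (\ref{NC}) the conditional supremum in (\ref{main}) tends to zero in probability too, and it is bounded by (\ref{minami}). Averaging gives (b). Theorem \ref{thm} is proved.

\subsection{Proofs of the lemmas}

\textbf{Proof of Lemma \ref{l:det}.}
Here $\omega_j,g_0$ denote the limiting quantities. Let $f_\mu,f_\nu$ be the Stieltjes transforms of $\mu,\nu$. The subordination theorem of \cite[Section 1.3]{AHK}, after the substitution $z\to1/z$, states the following. If $\mu,\nu\ne\delta_0$, there are analytic functions $\Omega_1:\mathbb C^+\to\mathbb C\setminus[0,\infty)$ and $\Omega_2:\mathbb C^+\to\mathbb C^+$ such that
\begin{equation}\label{mult}
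zf(z)=\Omega_1f_\mu(\Omega_1)=\Omega_2f_\nu(\Omega_2)=\frac{\Omega_1\Omega_2}{z-\Omega_1\Omega_2}.
\end{equation}
Hence
\begin{equation}\label{mult2}
z/\Omega_1=\Omega_2+1/f_\nu(\Omega_2),\qquad z/\Omega_2=\Omega_1+1/f_\mu(\Omega_1).
\end{equation}
Since $\mu,\nu$ are not point masses, the functions on the right map $\mathbb C^+$ into the open lower half-plane. In particular, $\Omega_1/z\in\mathbb C^+$.

Let $z=1+i\eta$, $\eta\to0$, and $f_0=f(1+i0)$. The product $(\Omega_1/z)\Omega_2$ tends to $f_0/(1+f_0)\in\mathbb C^+$. So along a subsequence the argument of one of the factors has a limit in $(0,\pi)$. This factor cannot approach $0$ or $\infty$, since then $f_0$ would be real by (\ref{mult}). It thus has a limit point in $\mathbb C^+$, and by (\ref{mult2}) so has the other factor along the same subsequence. Denote the limits by $\Omega_1,\Omega_2$ and put
\[
\omega_1=\frac{\Omega_1}{1+\Omega_1},\qquad\omega_2=-\frac1{1+\Omega_2}.
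\]
Substituting $x=s/(1+s)$ and $y=-1/(1+t)$, we find that all three terms of (\ref{sub}) at $z=0$ equal $g_0=(1+f_0)(1+\Omega_1)(1+\Omega_2)$. The identity
\[
\frac{x(1-x)}{x-\omega_1}=\frac s{s-\Omega_1}-\frac s{1+s}
\]
gives (\ref{dens}).

Let $x,y$ be independent with laws $\mu_X,\mu_Y$. Put $\zeta(t)=(t+\omega_2)/(t-\omega_1)$ and
\[
\zeta_1=\zeta(x)=1-\frac1{g_0(x-\omega_1)},\qquad\zeta_2=\frac1{\zeta(-y)}=1-\frac1{g_0(y-\omega_2)}.
\]
By (\ref{sub}) and its imaginary part, $\E\zeta_j=0$ and $\E|\zeta_1|^2=\Im\omega_2/\Im\omega_1=1/\E|\zeta_2|^2$.

Suppose that $x$ and $-y$ have atoms of masses $p,q$ at the same point $t$, and put $\zeta_0=\zeta(t)$. The Schwarz inequality gives
\[
\E|\zeta_1|^2\ge\frac p{1-p}|\zeta_0|^2,\qquad\E|\zeta_2|^2\ge\frac q{1-q}|\zeta_0|^{-2}.
\]
Thus $p+q\le1$. If equality holds, each $\zeta_j$ takes just one more value, namely $-p\zeta_0/q$ and $-q/(p\zeta_0)$. Then the second atoms of $x$ and $-y$ coincide as well, which is the case (\ref{exc}). Therefore
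\begin{equation}\label{atoms}
\mu(\{s\})+\nu(\{1/s\})<1,\qquad s>0.
\end{equation}
If (\ref{NC}) failed along a subsequence with $\delta_n\to0$ and $s_n\to s\in[0,\infty]$, weak convergence would contradict either (\ref{atoms}) or $\mu,\nu\ne\delta_0$.

The Jacobian is singular exactly when $\E\zeta_1^2\,\E\zeta_2^2=1$. Since $\E|\zeta_1\zeta_2|^2=1$, this forces $\zeta_1\zeta_2$ to be real almost surely. Then $\zeta(x)$ and $\zeta(-y)$ lie on one line through the origin. This line meets the circle $\zeta(\mathbb R\cup\{\infty\})$ in two points, $\zeta_0$ and $-b\zeta_0$. The conditions $\E\zeta_j=0$ give $p/(1-p)=b$ and $q/(1-q)=1/b$ for the masses at $\zeta_0$. So $p+q=1$, contrary to (\ref{atoms}). $\quad\Box$

\medskip
\textbf{Proof of Lemma \ref{l:local}.}
Let $\xi$ run over an orthogonal basis of the skew-Hermitian matrices with $\|\xi\|_2^2=2/\beta$. For arbitrary complex matrices $M,M'$,
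\begin{equation}\label{contr}
\begin{gathered}
\sum_\xi\xi M\xi=-\Tr M+(2-\beta)M^T,\\
\sum_\xi\Tr\xi M\,\Tr\xi M'=-\Tr MM'+(2-\beta)\Tr M^TM'.
\end{gathered}
\end{equation}
For a matrix function $\mathcal P(U)$ put $\dv\mathcal P=n^{-2}\sum_\xi\partial_\xi\Tr\xi\mathcal P$. The invariance of the Haar measure gives, for scalar $\psi$,
\begin{equation}\label{ibp}
|\E\,\psi\dv\mathcal P|\le Cn^{-2}\,\E\|\mathcal P\|_2|\nabla\psi|.
\end{equation}
We have $\partial_\xi G=-G[\xi,X]G$ and $\partial_\xi T=[\xi,T]$ for $T$ of type 1, while matrices of type 2 are constant. By (\ref{contr}), the factor $G$ in a product $\mathcal P_1G\mathcal P_2$ contributes to the divergence
\begin{equation}\label{ruleG}
\av{\mathcal P_1G}\av{XG\mathcal P_2}-\av{\mathcal P_1GX}\av{G\mathcal P_2}+O\big(n^{-2}\|\mathcal P_1G\|_2\|G\mathcal P_2\|_2\big).
\end{equation}
A factor $T$ of type 1 in $\mathcal P_1T\mathcal P_2$ contributes
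\begin{equation}\label{ruleT}
\av{\mathcal P_1T}\av{\mathcal P_2}-\av{\mathcal P_1}\av{T\mathcal P_2}+O\big(n^{-2}\|T\|\,\|\mathcal P_1\|_2\|\mathcal P_2\|_2\big).
\end{equation}

Define the random variables $\alpha_1,\alpha_2$ by
\[
\av{GX}=1+g(\omega_1+\alpha_1)=g(z-\omega_2-\alpha_2),
\]
so that $\alpha_1+\alpha_2=z+1/g_0-1/g$. For $T$ of type $j$, the two rules and the identity $XG=1-(Y-z)G$ give
\[
\mathcal D_j(T):=g\big(\av{(G-M_j)T}-\alpha_j\av{GTM_j}\big)=\pm\dv(GTM_j)+O\Big(\|T\|\frac{1+\Im g}{n\eta}\Big).
\]
The left side is a polynomial in the four traces $g$, $\av{GX}$, $\av{GT}$, $\av{GTM_j}$. Let $\chi$ be a smooth compactly supported function of these traces, equal to $1$ on a large fixed ball. On its support $\|G\|_2\le C\sqrt{n/\eta}$, and the gradients of the traces are at most $C\|G\|_2/(n\eta)$. Thus (\ref{ibp}) gives, for $\widehat{\mathcal D}=\chi\mathcal D_j(T)$,
\[
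\E|\widehat{\mathcal D}|^{2p}\le C_p\|T\|\big((n\eta)^{-1}\E|\widehat{\mathcal D}|^{2p-1}+(n\eta)^{-2}\E|\widehat{\mathcal D}|^{2p-2}\big).
\]
Hence $\|\widehat{\mathcal D}\|_{L^{2p}}\le C_p\|T\|^{1/2}/(n\eta)$.

Fix a constant $b\ge2\max_j\|M_j\|$. Let $\mathfrak T_j$ consist of the matrices $T(M_j/b)^l$, $l\ge0$, where $T$ is the identity or the given test matrix of type $j$. Put
\[
\Theta(z)=|\alpha_1|+|\alpha_2|+\sup_{j,\,T\in\mathfrak T_j}|\av{(G-M_j)T}|,\qquad\mathcal D=\sum_{j,\,T\in\mathfrak T_j}|\mathcal D_j(T)|.
\]
Let $c_0$ be small. On the event $\Theta\le2c_0$ all the cutoffs equal $1$. Since the norms in $\mathfrak T_j$ decay geometrically,
\begin{equation}\label{Dmom}
\|\mathcal D\,\mathbf 1_{\Theta\le2c_0}\|_{L^p}\le C_p/(n\eta).
\end{equation}
On the same event $\Theta\le C(|\alpha_1|+|\alpha_2|+\mathcal D)$, and
\[
g-g_0=\av{M_j^2}\alpha_j+O(\Theta^2+\mathcal D),\qquad g-g_0=g_0^2(\alpha_1+\alpha_2)+O(\Theta^2+|z|).
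\]
By (\ref{stab}) and the smallness of $c_0$,
\begin{equation}\label{self}
\Theta\le2c_0\quad\Longrightarrow\quad\Theta\le C(\mathcal D+|z|).
\end{equation}

To start an induction in $\eta$ we use the global law. For fixed $z\in\mathbb C^+$ the system (\ref{sub}) has a unique solution $\omega_1(z),\omega_2(z)\in\mathbb C^+$ \cite{BB}. Asymptotic freeness \cite{Vo,CS} and Biane's theorem \cite[Theorem 3.1]{Bi} give
\[
\E\av{G(z)\varphi(X)}\to\int\frac{\varphi(x)\mu_X(dx)}{x-\omega_1(z)},\qquad
\E\av{G(z)\varphi(Y)}\to\int\frac{\varphi(y)\mu_Y(dy)}{y-\omega_2(z)}.
\]
(For unbounded $Y$, expand $G$ in powers of $X(Y-z)^{-1}$ when $\Im z>1$ and use Vitali's theorem.) These traces are $Cn^{-1/2}$-Lipschitz in $U$, and we may take $\det U=1$. So a fixed deviation from the mean has exponentially small probability \cite[Section 4.4]{AGZ}. By uniqueness and the implicit function theorem, $\omega_j(z)$ tends to the solution of Lemma \ref{l:det} as $z\to0$. Thus for a small fixed $\eta_0$ and $|E|\le c$ we have $\Theta(E+i\eta_0)\le c_0$ outside an event of probability $Ce^{-cn}$.

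Put $\eta_l=(1-c_1)^l\eta_0$ with small $c_1$. Since $|\partial_\eta\av{GT}|\le\|T\|\Im g/\eta$, the bound $\Theta\le c_0$ at $\eta_l$ implies $\Theta\le2c_0$ on $[\eta_{l+1},\eta_l]$. By (\ref{Dmom}) and (\ref{self}), it then implies $\Theta\le c_0$ at $\eta_{l+1}$ outside an event of probability $C_p(n\eta_l)^{-p}$. Summing over $l$, we get $\Prob\{\Theta(z)>2c_0\}\le C_p(n\eta)^{-p}$. One more application of (\ref{Dmom}) and (\ref{self}) completes the proof. $\quad\Box$

\medskip
\textbf{Proof of Lemma \ref{l:eth}.}
Write $\eta=\eta_*$ and $G=G(i\eta)$, so that $(n\eta)^{-1}=\eta^{3/4}$. Let $(G',M_1',\omega_1')$ be either $(G,M_1,\omega_1)$ or $(G^*,M_1^*,\bar\omega_1)$. Put $\mathcal S(T)=\av{GQG'T}$ and
\[
\Phi=\frac{\eta^2}n\|GQG'\|_2^2=\av{\Im G\,Q\,\Im G\,Q}=\tfrac12\Re\big(\av{GQG^*Q}-\av{GQGQ}\big).
\]
By (\ref{number}), $\Phi\prec1/\eta$. We show that $\Phi\prec\phi$, with non-random $1\le\phi\le1/\eta$, implies $\Phi\prec\phi^{1/4}$. Iteration then gives $\Phi\prec1$, that is, $\|\eta^2GQG^*\|_2^2\prec n\eta^2=n^{-1/7}$.

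Let $P$ be the spectral projection of $K$ on $[-l,l]$, where $l=\sqrt{\eta/\phi}\ge\eta$. By (\ref{number}),
\[
\|GQG'\|_1\le\|P\|_2\|GQG'\|_2+C\|(1-P)G\|_2\|G'\|_2\prec\frac{n\sqrt{l\phi}}\eta+\frac n{\sqrt{l\eta}} .
\]
So with $s=\phi^{1/4}\eta^{-3/4}$ we have $\mathcal S(T)\prec s\|T\|$. Also $\|GQG'\|_2\prec s\sqrt{n/\eta}$.

Apply (\ref{ruleG}) and (\ref{ruleT}) to $\mathcal P=GQG'T$ with a test matrix $T$. The factor $Q$ contributes $O_\prec(1)$ by (\ref{number}). Since $s/(n\eta)=\phi^{1/4}$, we get $\dv\mathcal P=\mathcal D+O_\prec(\phi^{1/4})$, where
\[
\mathcal D=g\,\mathcal S(TX)-\av{GX}\mathcal S(T)+\mathcal S(1)\av{XG'T}-\mathcal S(X)\av{G'T}+\big[\mathcal S(T)-\mathcal S(1)\av T\big],
\]
and the bracket is present only for type 1. Each trace $\mathcal S$ here has gradient at most $C(\|GQG'\|_2+\|G\|_2)/(n\eta)$. Hence $|\nabla\mathcal D|\prec\phi^{1/4}\sqrt{n/\eta}$ and $n^{-2}\|\mathcal P\|_2|\nabla\mathcal D|\prec\phi^{1/2}$. All these quantities are bounded deterministically by powers of $n$. So (\ref{ibp}) yields
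\[
\E|\mathcal D|^{2p}\le n^\varepsilon\big(\phi^{1/4}\E|\mathcal D|^{2p-1}+\phi^{1/2}\E|\mathcal D|^{2p-2}\big)+1,
\]
and therefore $\mathcal D\prec\phi^{1/4}$.

Write $\approx$ for equality up to $O_\prec(\phi^{1/4})$. By Lemma \ref{l:local}, the traces in $\mathcal D$ which contain one resolvent may be replaced by their non-random approximations. For type 1 this gives
\begin{equation}\label{two}
g_0\,\mathcal S(T(X-\omega_1))\approx\av{M_1'T}\,\mathcal S(X-\omega_1').
\end{equation}
Take $G'=G^*$ and $T=QM_1$. Since $\av{QM_1M_1^*}=0$, we get $\av{GQG^*Q}\approx0$.

Now let $G'=G$, $\alpha_1=\mathcal S(X-\omega_1)$ and $\alpha_2=-\mathcal S(X+\omega_2)$. Then $g_0^2(\alpha_1+\alpha_2)=g_0\mathcal S(1)$. Relation (\ref{two}) with $T=M_1$ reads $g_0\mathcal S(1)\approx\av{M_1^2}\alpha_1$. For $T=M_2$ use $XG=1-(Y-i\eta)G$ and $\av{M_1X}=-\omega_2g_0$. The first two terms of $\mathcal D$ then reduce to $-g_0\mathcal S(1)$, and the next two to $\av{M_2^2}\alpha_2$. Thus $g_0\mathcal S(1)\approx\av{M_2^2}\alpha_2$, and (\ref{stab}) gives $\alpha_1\approx0$. By (\ref{two}) with $T=QM_1$, we obtain $\av{GQGQ}\approx0$. Hence $\Phi\prec\phi^{1/4}$. $\quad\Box$

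\medskip
\textbf{Proof of Lemma \ref{l:sine}.}
Let $Z$ be an independent GOE or GUE matrix with off-diagonal variance $1/n$, and let $t_*=n^{-29/30}$. We use the following case of the theorem of Landon, Sosoe and Yau \cite[Theorem 2.2 and the remark after it]{LSY}.

\smallskip
\emph{Let $K$ be non-random, $\|K\|\le n^C$, and $c\le\Im g(E+i\eta)\le C$ for $|E|\le n^{-1/4}$, $n^{-59/60}\le\eta\le10$. Let $w(z)\in\mathbb C^+$ be the unique solution of $w=g(z+t_*w)$, and let $|E|\le n^{-1/4}/2$. Then the correlation functions of $K+\sqrt{t_*}Z$, centered at $E$ and rescaled by $n\Im w(E+i0)/\pi$, converge vaguely to $R_k^\beta$.}
\smallskip

By Lemma \ref{l:local} and a net argument, our $K$ satisfies these assumptions with probability tending to one. Moreover, $g(z)=g_0+o(1)$ for $|z|\le n^{-1/4}$, $\Im z\ge n^{-59/60}$. Rouch\'e's theorem then gives $w(E+i0)=g_0+o(1)$. By the method of moments, the assertion of the lemma holds for $K_{t_*}$, where
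\[
K_t=K+\sqrt tZ-bt
\]
and $b=b_n$ is any bounded real sequence. We will choose $b$ so that
\begin{equation}\label{compare}
\E\,\mathcal O(K_{t_*})-\E\,\mathcal O(K)\to0,\qquad\mathcal O=\Psi\big(g(\zeta_1/n),\dots,g(\zeta_l/n)\big),
\end{equation}
for all fixed $\zeta_i\in\mathbb C^+$ and smooth compactly supported $\Psi$. This suffices, because the functions $g(\zeta/n)$ are tight, and their locally uniform convergence implies the vague convergence of $\sum\delta_{n\kappa_j}$.

Put $Q_1=X-\overline X$, $\sigma^2=\overline{Q_1^2}$ and $Q_2=Q_1^2-\sigma^2$. We have $\sigma^2\ge c$, since $\mu_X$ is not a point mass. The numbers $c_j=\av{M_1Q_j}$ are real, since $\Im M_1=\Im\omega_1\,M_1M_1^*$. Let $G,G'$ be the resolvents at points $z,z'$ of the region $|z|\le\eta_*/2$, $|\Im z|\ge c/n$. We claim that, uniformly in this region,
\begin{equation}\label{micro}
|\av{GQ_j}-c_j|+n^{-2}|\Tr GG'Q_2|+n^{-2}|\Tr GQ_1G'Q_1|\prec n^{-1/28}.
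\end{equation}
Indeed, in the eigenbasis of $K$, Lemma \ref{l:eth} and the trivial bound give $(Q_j)_{aa}\prec n^{-1/28}|\kappa_a-i\eta_*|/\eta_*$. Together with (\ref{number}) this bounds $\av{(G-G(i\eta_*))Q_j}$ and the second term. Lemma \ref{l:local} at $i\eta_*$ then gives the bound for the first term. The third term is at most $Cn^{-2}(\|G\|_1+\|G'\|_1)(n\|P_*Q_1P_*\|^2+1/\eta_*)$.

Let $\mathbf L=\sum_\xi\partial_\xi^2$. Let $\mathbf L_0$ be the Laplacian on Hermitian matrices, normalized so that $\mathbf L_0/2n$ generates the addition of $\sqrt tZ$, and let $\nabla_0$ be the corresponding gradient. Put $\ell(z)=\ln\det(K-z)$. We have $\partial_\xi\ell=\Tr\xi[Q_1,G]$ and $\partial_\xi^2\ell=\Tr G[\xi,[\xi,Q_1]]-\Tr(G[\xi,Q_1])^2$. So (\ref{contr}) gives
\begin{align*}
\mathbf L\ell={}&2\Tr Q_1\Tr G-2n\Tr GQ_1+2(\Tr GQ_1)^2-2\Tr G\,\Tr GQ_1^2\\
&-2(2-\beta)\Tr\big(G^2Q_1^2-GQ_1GQ_1\big),\\
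\nabla\ell(z)\cdot\nabla\ell(z')={}&\tfrac4\beta\Tr\big(GG'Q_1^2-GQ_1G'Q_1\big).
\end{align*}
In the flat case,
\[
\mathbf L_0\ell=-(\Tr G)^2-(2-\beta)\Tr G^2,\qquad\nabla_0\ell(z)\cdot\nabla_0\ell(z')=\tfrac2\beta\Tr GG'.
\]
Choose $b=(c_2-\av{Q_1})/(2\sigma^2)$, and let $\partial_0$ be the derivative in the direction of the identity matrix, so that $\partial_0\ell=\Tr G$. By (\ref{micro}), up to errors $O_\prec(n^{2-1/28})$,
\[
\mathbf L\ell=2\sigma^2(\mathbf L_0-2nb\,\partial_0)\ell+2n^2(c_1^2-c_1),\qquad
\nabla\ell(z)\cdot\nabla\ell(z')=2\sigma^2\,\nabla_0\ell(z)\cdot\nabla_0\ell(z').
\]
Since $g=-n^{-1}\partial_z\ell$, Cauchy's formula gives the same relations for $g$, without the constant term. By the chain rule,
\begin{equation}\label{gen}
\Big(\frac1{2n}\mathbf L_0-b\,\partial_0\Big)\mathcal O=\frac1{4n\sigma^2}\mathbf L\mathcal O+O_\prec(n^{1-1/28}).
\end{equation}

Now let $t\le t_*$, and condition on $Z$ with $\|Z\|\le3$; the complementary event is exponentially rare. The proofs of Lemmas \ref{l:local} and \ref{l:eth} use only the limiting NCM of $Y$, so they apply uniformly to the matrices $Y+\sqrt tZ$. The numbers $\omega_j$, and hence $b$, change by $O(\sqrt t)$. The points $bt+\zeta_i/n$ stay in the region of (\ref{micro}). Thus (\ref{gen}) holds at $K_t$. The integral of $\mathbf L\mathcal O$ over $U$ vanishes, and therefore $|\frac d{dt}\E\,\mathcal O(K_t)|\le n^{1-1/28+\varepsilon}$. Integration up to $t_*=n^{-1+1/30}$ proves (\ref{compare}). $\quad\Box$

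\medskip
\textbf{Proof of Lemma \ref{l:transfer}.}
Put $\varepsilon_n=\min\{1,\frac12\min_j|n\kappa_j/a_0-y|\}$. By Lemma \ref{l:sine}, $1/\varepsilon_n=O_P(1)$. On the disk,
\[
\|G_x\|_2^2\le C\varepsilon_n^{-2}n^2\,\Im g(i/n)=O_P(n^2),\qquad\|G_x\|_1\le C\varepsilon_n^{-1}\|G(i/n)\|_1=O_P(n^{1+1/30}).
\]
With $Q=X(1-X)-a_0$ we have $K(1+x/n)=G_x^{-1}-xQ/n+O(n^{-2})$. Split $Q$ by the projection $P_*$, and use Lemma \ref{l:eth} and $\|(1-P_*)G_x\|\le2/\eta_*$. This gives
\[
\big\||G_x|^{1/2}\big(K(1+x/n)-G_x^{-1}\big)|G_x|^{1/2}\big\|=O_P(n^{-1/15}).
\]
The matrix $|G_x|^{1/2}G_x^{-1}|G_x|^{1/2}$ is unitary. So the Neumann series bounds the trace norm in the lemma by $O_P(n^{-1/15})\|G_x\|_1=o_P(n)$. For $x=y$ this unitary matrix has eigenvalues $\pm1$, and a Hermitian perturbation of norm less than $1$ preserves its inertia. $\quad\Box$

\medskip
\textbf{Proof of Lemma \ref{l:gamma}.}
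In probability, $\mathbf p^*\mathbf p\to1$ and $\mathbf p^*X_\lambda\mathbf p\to\int x\,\mu_X(dx)$. This gives the convergence of $\mathcal T_n$. If $M$ is independent of $\mathbf p$, then
\begin{equation}\label{quad}
\E_{\mathbf p}\|\mathbf p^*M\mathbf p\|\le C\|M\|_1/n,\qquad\E_{\mathbf p}\|M\mathbf p\|^2\le C\|M\|_2^2/n.
\end{equation}
Apply this on the boundaries of the disks of Lemma \ref{l:transfer}, and use Cauchy's formula. On the disks of half the radius we obtain $\|K(\lambda)^{-1}S_x\|=O_P(\sqrt n)$ and
\[
\Gamma_n(x)=S^*G_xS+o_P(1),\qquad S=(\mathbf p,X\mathbf p).
\]
By the Gram--Schmidt procedure, $\mathbf p$ is a Gaussian matrix with independent entries of variance $1/n$, multiplied on the right by $1+o_P(1)$. So it is enough to study $S^*G_xS$ for Gaussian $\mathbf p$.

Given $U$, the entries of $S^*G_xS$ have variances at most $C\|G_x\|_2^2/n^2=O_P(1)$. Their means are $0$ or $\av{G_xX^l}$, $l\le2$. By the resolvent identity, $\av{G_xX^l}-\av{G(iL/n)X^l}=O_P(1)$ for fixed $L$. By Lemma \ref{l:local}, the last trace is bounded with probability at least $1-C/L$. Thus the functions $\Gamma_n$ are tight. The last quantity in (\ref{asb}) is tight by (\ref{bounds}). Skorokhod's representation now gives all assertions except the final sentence.

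Let $\kappa_1,\dots,\kappa_{4dr}$ be the eigenvalues of $K$ nearest to zero, with eigenvectors $u_j$. Put $\mathbf a_j=\sqrt n\,S^*u_j$, and write
\begin{equation}\label{split}
S^*G_xS=\sum_{j\le4dr}\frac{\mathbf a_j\mathbf a_j^*}{n\kappa_j-a_0x}+S^*\widetilde G_xS,
\end{equation}
where $\widetilde G_x$ is $G_x$ with these eigenvalues removed. By Lemma \ref{l:eth}, the Gram matrix of the vectors $u_j,Xu_j$ converges to a non-random matrix. The limit consists of equal $2\times2$ blocks with determinant $\lim\sigma^2>0$. So the conditional law of $(\mathbf a_j)$ given $U$ converges to a fixed non-degenerate Gaussian law.

Let $P$ project on the span of the $u_j,Xu_j$. The $\mathbf a_j$ depend only on $U$ and $P\mathbf p$. For $l\le2$, Lemma \ref{l:eth} gives
\[
|\widetilde G_xX^lu_j|=|\widetilde G_x(X^l-\overline{X^l})u_j|=o_P(n).
\]
By (\ref{quad}), replacing $\mathbf p$ with $(1-P)\mathbf p$ in the last term of (\ref{split}) changes it by $o_P(1)$. Hence, along a subsequence,
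\[
\Gamma(y_i)=\sum_{j\le4dr}\frac{\mathbf a_j\mathbf a_j^*}{t_j-a_0y_i}+\widetilde\Gamma_i,
\]
where $a_0,\mathbf a_j$ now denote the limits, $t_j=\lim n\kappa_j$, and $(\mathbf a_j)$ is independent of $(t_j,\widetilde\Gamma_i)$. By Lemma \ref{l:sine} the numbers $t_j,a_0y_i$ are almost surely distinct. The last term of (\ref{split}) has a non-negative derivative at $y_i$, and the $\mathbf a_j$ span the whole space. So $\Gamma'(y_i)>0$.

Consider the polynomial map $(\mathbf a_j)\mapsto(\Gamma(y_i))$. Take the point at which each of the $4d$ coordinate vectors $e_l$ occurs $r$ times among the $\mathbf a_j$. Since Cauchy matrices are invertible, the image of the differential there contains $(e_lv_i^*+v_ie_l^*)_{i\le r}$ for every $l$ and arbitrary vectors $v_i$. So the differential is onto at one point, and therefore almost everywhere. Such a map preserves absolute continuity. $\quad\Box$

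\medskip
\textbf{Proof of Lemma \ref{l:osc}.}
It suffices to show that $q_n(x_n)-q_n(x_n')\to0$ whenever $x_n,x_n'\to y$ avoid the null sets of Proposition \ref{p:count}. By (\ref{bounds}) the sums in (\ref{count}) are bounded in $L^2$. So we need only show that their difference tends to zero in probability along the subsequence of Lemma \ref{l:gamma}. The field $F$ is kept independent of $(U,\mathbf p)$.

Almost surely the $\Gamma(y_i)$ are invertible. Put $\Xi=\Gamma^{-1}$ and $\Xi_n=\Gamma_n^{-1}$, shrinking the disks if necessary. Then $\Xi'(y_i)<0$, and the law of $(\Xi(y_i))$ is absolutely continuous.

Hermitian matrices of corank $l$ form a submanifold of codimension $l+\beta l(l-1)/2$. By Sard's theorem, almost surely the map $\theta\mapsto(\Xi(y_i)+\mathcal T(\theta))_{i\le r}$ is transversal to all products of these submanifolds. Fix such a realization of the sequence $(U,\mathbf p)$. Let $\mathcal M_i$ be the set of matrices of corank at least $k_i$, and put
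\[
D(\theta)=\max_i\dist\big(\Xi(y_i)+\mathcal T(\theta),\,\mathcal M_i\big),\qquad\mathcal Z_\infty=\{\theta:D(\theta)=0\}.
\]
The codimensions for the coranks $k_i$ add up to $d$. So $\mathcal Z_\infty$ is finite, at each $\theta_*\in\mathcal Z_\infty$ the coranks are exactly $k_i$, and
\begin{equation}\label{trans}
D(\theta)\ge c|\theta-\theta_*|\quad\text{near }\theta_*.
\end{equation}

For real $x$ near $y_i$, decompose the space into $\ker S_x^*$ and the range of $K(\lambda)^{-1}S_x$. These subspaces are orthogonal for both forms $K(\lambda)$ and $K_\theta(\lambda)$. By (\ref{pert}),
\[
n_-(K_\theta(\lambda))=n_-(K(\lambda))-n_-(\Gamma_n(x))+n_-(\Xi_n(x)+\mathcal T_n).
\]
The first two terms on the right do not depend on $x$. In view of (\ref{inertia}), if for each $i$ the matrix $n(H(U_\theta)-1)$ has $k_i$ eigenvalues within a small distance $\varepsilon$ of $y_i$, then $k_i$ eigenvalues of $\Xi_n(x)+\mathcal T_n$ change sign there. Consequently
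\begin{equation}\label{near}
D(\theta)\le C\varepsilon+o(1).
\end{equation}
In particular, the points of $\mathcal Z(x_n)$ and $\mathcal Z(x_n')$ accumulate only at $\mathcal Z_\infty$.

Fix $\theta_*\in\mathcal Z_\infty$. Since $\Xi'(y_i)<0$, the function $\det(\Xi(x)+\mathcal T(\theta_*))$ has a zero of order exactly $k_i$ at $y_i$. Take a small circle around $y_i$. For $\theta$ in a fixed neighborhood of $\theta_*$ and large $n$, the matrix $1+\mathcal T_n\Gamma_n$ has a bounded inverse on this circle. Its determinant equals $\det(H(U_\theta)-\lambda)/\det(H(U)-\lambda)$. By Rouch\'e's theorem, the circle encloses exactly $k_i$ eigenvalues of $n(H(U_\theta)-1)$, and at $\theta=\theta_*$ they tend to $y_i$. On the circle, (\ref{asb}) and the formula
\[
K_\theta(\lambda)^{-1}=K(\lambda)^{-1}-K(\lambda)^{-1}S_x(1+\mathcal T_n\Gamma_n)^{-1}\mathcal T_nS_{\bar x}^*K(\lambda)^{-1}
\]
show that $K_\theta(\lambda)^{-1}$ and each of its $\theta$-derivatives have Hilbert--Schmidt norm $O(n)$.

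Let $P_i$ be the projection for the enclosed eigenvalues, and put $\mathcal Y_i=n(H(U_\theta)-1)P_i$. Both are contour integrals of the right side of the second line of (\ref{lin}), with bounded weights, over a contour of length $O(1/n)$. Hence they and each of their $\theta$-derivatives have bounded norm and bounded rank. By the Sobolev inequality, the functions $s_i^2=F^{(i)*}P_iF^{(i)}$ and $F^{(i)*}\mathcal Y_iF^{(i)}$ have $C^2$-norms $O_P(1)$. Moreover, $s_i(\theta_*)$ has a fixed absolutely continuous law. Discarding an event of arbitrarily small probability, we may assume that these norms are bounded and that the spectra of the $s_i(\theta_*)$ stay away from $1$.

If some $s_i(\theta_*)$ has an eigenvalue below $1$, neither $\mathcal Z(x_n)$ nor $\mathcal Z(x_n')$ has a point near $\theta_*$. Otherwise the maps
\[
h=\bigoplus_is_i^{-1}F^{(i)*}\mathcal Y_iF^{(i)}s_i^{-1}
\]
are bounded in $C^2$ near $\theta_*$, and $h(\theta_*)\to\diag y$. By (\ref{trans}) and (\ref{near}), every $C^1$-limit $h_\infty$ of them satisfies $\|h_\infty(\theta)-\diag y\|\ge c|\theta-\theta_*|$. So $h'(\theta_*)$ has a bounded inverse for large $n$. By the inverse function theorem, $\mathcal Z(x_n)$ and $\mathcal Z(x_n')$ each have exactly one point near $\theta_*$. These points $\theta_n,\theta_n'$ tend to $\theta_*$.

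It remains to compare their weights. Let $\xi$ be an independent copy of $\xi_1$. Omitting $\lambda$, we have
\[
\partial_\xi(U^*K^{-1}U)=U^*\big([K^{-1},\xi]-K^{-1}[\xi,X_\lambda]K^{-1}\big)U.
\]
At $U_\theta$ and on our circles, this expression and its first $\theta$-derivatives are sums of terms $M\xi M'$ with $\|M\|_2,\|M'\|_2\le Cn$. The norm of such a term is $O(n)$ in every $L^p$ with respect to $\xi$. So $\partial_\xi P_i$ and $\partial_\xi\mathcal Y_i$ are bounded and Lipschitz in $\theta$ in every $L^p$, and they have bounded rank. The Jacobian in the definition of $J$ is formed from these matrices, from $P_i,\mathcal Y_i$, and from independent Gaussian matrices. Thus its values at $U_{\theta_n}$ and $U_{\theta_n'}$, multiplied by the indicators of admissibility, are bounded in $L^2$ and differ by $o_P(1)$. Therefore
\[
J(U_{\theta_n},x_n)-J(U_{\theta_n'},x_n')\to0.
\]
Both weights are bounded below by (\ref{bounds}) and (\ref{asb}). Summing over the finite set $\mathcal Z_\infty$ completes the proof. $\quad\Box$

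\end{document}
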